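# Viana maps mix exponentially

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SRB measure of a Viana map has exponential decay of correlations for Hölder observables, up to a finite period. The best previous bound was $e^{-c\sqrt n}$. We show that this older bound is sharp in general if one observable is only bounded. For large base degree we also prove that the SRB measure depends differentiably on the map. The proof uses transversality and needs no information about the central Lyapunov exponent. It therefore applies without Viana's restrictions on the quadratic parameter and the size of the coupling.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $Y=\mathbb T\times\mathbb R$. For an integer $d\ge16$, $a\in\mathbb R$ and $\alpha>0$, put
$$F(\theta,x)=(d\theta,\ a+\alpha\sin 2\pi\theta-x^2).$$
Our standing assumption is that, for some compact interval $I\subset(-2,2)$, the map $F$ sends $M=\mathbb T\times I$ into its interior.

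This holds if $a\in(1,2)$, the point $0$ is strictly preperiodic for $a-x^2$, and $\alpha$ is small. In that case the maps in a small $C^3$ neighbourhood of $F|_M$ are the *Viana maps* [V]. They have a curve of critical points and need not be skew products.

An invariant probability measure $\mu$ of a map $G$ is *physical* if its basin, the set of points whose orbits equidistribute to $\mu$, has positive Lebesgue measure. We write
$$\operatorname{Cor}_n^\mu(\phi,\psi)=\int(\phi\circ G^n)\,\psi\,d\mu-\int\phi\,d\mu\int\psi\,d\mu .$$

### Previous results

Viana [V] proved that his maps have two positive Lyapunov exponents almost everywhere. Alves [A] and Alves–Viana [AV] showed that they have a unique physical measure, the SRB measure. It is absolutely continuous and depends continuously on the map.

Alves, Luzzatto and Pinheiro [ALP] proved superpolynomial decay of correlations. Baladi–Gouëzel [BG] and Gouëzel [G] improved this to
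$$|\operatorname{Cor}^\mu_n(\phi,\psi)|\le Ce^{-c\sqrt n}\qquad(\psi\text{ Hölder},\ \phi\text{ bounded}).\tag{1}$$
The possibility of a faster rate was raised in Luzzatto's survey [L]. To my knowledge, (1) has remained the best bound. The known large deviation bounds are also stretched exponential [AFLV, AF]. Delplanque and Li [DL] recently proved exponential mixing for a different measure, the measure of maximal entropy.

### New results

The first theorem uses only the standing assumption.

**Theorem A.** *There is a $C^3$ neighbourhood of $F|_M$ in which every map $G$ has the following properties.*

1. *$G$ has finitely many physical measures. They are ergodic, and their basins cover Lebesgue almost all of $M$.*
2. *For each physical measure $\mu$ there is $p\ge1$ such that $\mu$ is the average of $p$ probability measures $\nu$, cyclically permuted by $G$, that are exponentially mixing for $G^p$. That is, for every $\beta\in(0,1]$ there are $C>0$ and $\tau<1$ with*
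$$|\operatorname{Cor}^\nu_{pn}(\phi,\psi)|\le C\tau^n\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}.$$
*If $\mu$ is mixing, then $p=1$.*

A period is unavoidable when $a-x^2$ has a cycle of trapping intervals and $\alpha$ is small. A statement like part 1 was known for *generic* sufficiently smooth partially hyperbolic endomorphisms of the torus [T].

**Corollary B.** *Let $G$ be a Viana map whose SRB measure $\mu$ is mixing, as it is whenever (1) holds. Then correlations of Hölder observables decay exponentially. Moreover, for every continuous real $\phi$ and every $\delta>0$ there are $C,c>0$ such that*
$$\mu\Big\{\Big|\frac1n\sum_{j<n}\phi\circ G^j-\int\phi\,d\mu\Big|>\delta\Big\}\le Ce^{-cn}.$$

**Theorem C.** *Let $k\ge1$ and $d\ge16^{2k+1}$. There is a $C^{k+3}$ neighbourhood $\mathcal U$ of $F|_M$ with the following property. Let $t\mapsto G_t$ be a $C^k$ curve in $\mathcal U$, and suppose each $G_t$ has only one physical measure $\mu_t$, as Viana maps do. Then $t\mapsto\int\phi\,d\mu_t$ is $C^k$ for every $\phi\in C^\infty$. If $\mu_t$ is mixing, then*
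$$\frac d{dt}\int\phi\,d\mu_t=\sum_{n\ge0}\int D(\phi\circ G_t^n)_{G_t(z)}\,\partial_tG_t(z)\,d\mu_t(z),$$
*and the series converges exponentially fast.*

By contrast, such a linear response fails in the quadratic family itself [BBS].

**Theorem D.** *Let $a\in(1,2)$ be such that $0$ is strictly preperiodic for $a-x^2$. There are arbitrarily small $\alpha>0$ for which the SRB measure $\mu$ of $F$ satisfies, for some $C$ and all large $n$,*
$$\sup\{|\operatorname{Cor}^\mu_n(\phi,\psi)|:\ \|\phi\|_\infty\le1,\ \|\psi\|_{C^1}\le1\}\ \ge\ e^{-C\sqrt n}.$$

Thus no method that gives estimates against all bounded observables can prove Corollary B. This includes the expanding towers used for (1). Our results concern Viana's original range $d\ge16$. We do not treat the extension to $2\le d\le15$ made in [BST].

### Method

The starting idea is that of Tsujii and Zhang [TZ]: transversality of unstable cones makes the transfer operator quasi-compact, whatever the sign of the central exponent. Their work, like [AGT, CL], concerns local diffeomorphisms and Sobolev spaces of positive order. A fold does not preserve such spaces.

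We use the order $-1/2$ instead. By conformal invariance of the Dirichlet integral, a fold multiplies the squared $H^{-1/2}$ norm by at most $2$ at high frequencies. For $d\ge16$, fewer than half of the $d$ base branches can be mutually tangent. Transversality therefore gains more than the fold loses. The remaining frequencies are measured in $L^1$, where push-forward involves no Jacobian, using the kernel estimates of Baladi and Tsujii [BT].

## 2. The spaces

Fix $k\ge0$ with $d\ge16^{2k+1}$ and put $r=k+3$. Theorem A uses $k=0$. For $\ell\in\{0,\dots,k\}$ put
$$\sigma=\ell+\tfrac12,\qquad s=k+1-\ell\ge1 .$$

Choose a compact interval $I'\subset(-2,2)$ with $I\subset\operatorname{int}I'$ such that $F$ maps $M'=\mathbb T\times I'$ into $\operatorname{int}M$. Choose $\lambda\in[3,4)$ with $2|x|\le\lambda$ on $I'$. Fix a smooth function $\chi(x)\in[0,1]$, supported in $\operatorname{int}I'$ and equal to $1$ near $I$.

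Using a bounded linear extension operator, we regard each map near $F|_M$ as a map $G=F+(e_1,e_2)$ of $Y$, with $e_1,e_2$ compactly supported and $C^r$-small. We let $G$ range over a $C^r$ neighbourhood $\mathcal U$, which will be shrunk finitely many times. All constants in Sections 2–4 are uniform in $G\in\mathcal U$.

For a $C^r$ map $\Psi$ and a compactly supported distribution $u$ of order at most $r$, set $\langle\Psi_*u,\phi\rangle=\langle u,\phi\circ\Psi\rangle$. The transfer operator is $P=G_*$.

### Counting tangencies

**Lemma 1.** *There is an integer $m$ with $2\cdot16^k m<d$ such that, for every $\theta$, each open interval of length $8/(d-4)$ contains $\cos2\pi(\theta+j/d)$ for at most $m$ values of $j\in\{0,\dots,d-1\}$.*

*Proof.* Write these $d$ numbers as $\cos t_j$ with $0\le t_1\le\dots\le t_d\le\pi$. The $t_j$ are
$$t_1,\quad 2\pi/d-t_1,\quad 2\pi/d+t_1,\quad 4\pi/d-t_1,\ \dots$$
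with $t_1\le\pi/d$. Hence $(j-1)\pi/d\le t_j\le j\pi/d$. For $1\le j\le d-m$ this gives
$$\cos t_j-\cos t_{j+m}\ge\cos\frac{j\pi}d-\cos\frac{(j+m-1)\pi}d\ge\Delta,$$
where
$$\Delta=2\sin\frac{(m+1)\pi}{2d}\sin\frac{(m-1)\pi}{2d}=\cos\frac\pi d-\cos\frac{m\pi}d .$$
It suffices to have $\Delta\ge8/(d-4)$.

If $k=0$, take $m=\lfloor(d-1)/2\rfloor$. Then $2m<d$, and
$$\Delta\ge\cos(\pi/d)-\sin(\pi/d)>0.78>8/(d-4).$$

If $k\ge1$, take $m=\lceil2\sqrt d\rceil-1$. Then $2\cdot16^km<4\cdot16^k\sqrt d\le d$. Since $\sin x\ge3x/\pi$ on $[0,\pi/6]$, we get $\Delta\ge9(m^2-1)/(2d^2)\ge13/d>8/(d-4)$. ∎

### Cones

Put $A=2\pi\alpha$ and $\kappa=A/(d-4)$, so that $d\kappa-A=4\kappa$. Choose $\kappa_1\in(0,\kappa)$ with $d\kappa_1-A>\lambda\kappa$. In the frequency plane define
$$V=\{|\xi_1|\le\kappa|\xi_2|\},\qquad\Theta_0=\{|\xi_1|\ge\kappa_1|\xi_2|\}.$$
We have
$$\xi':=DF(\theta,x)^T\xi=\big(d\xi_1+A\cos(2\pi\theta)\,\xi_2,\ -2x\xi_2\big).\tag{2}$$
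If $\xi\in\Theta_0\setminus0$, then $|\xi_1'|\ge(d-A/\kappa_1)|\xi_1|>\lambda(\kappa/\kappa_1)|\xi_1|$. On $M'$ it follows that $\xi'\notin V$ and $|\xi_1'|>3|\xi_1|$.

By compactness, both properties persist for $G\in\mathcal U$. The complement of $V$ lies in $\Theta_0$, so we can iterate. For some $c>0$ and all $n\ge1$, $z\in M'$ and $\xi\in\Theta_0$,
$$\operatorname{dist}(DG^n(z)^T\xi,V)\ge c|\xi|,\qquad|DG^n(z)^T\xi|\ge c\,3^n|\xi|.\tag{3}$$

### Norms

By Lemma 1 we can fix $\varepsilon>0$ such that
$$\gamma_0:=(1+\varepsilon)^3(1+4\varepsilon^2\kappa^2)^{r}\sqrt{2\cdot16^km/d}<1 .$$
Fourier transforms are unitary, and frequencies on $Y$ lie in $2\pi\mathbb Z\times\mathbb R$. We norm $H^t(Y)$ by
$$\|u\|_{H^t}^2=\int(1+\varepsilon^2\xi_1^2+\xi_2^2)^t|\hat u|^2 .$$
On $H^t(\mathbb R)$ we use the weight $(1+\eta^2)^t$. The Fourier multiplier with symbol $q$ is written $q(D)$.

Take a smooth dyadic partition $1=\sum_{j\ge0}p_j$ of $\mathbb R^2$. Here $p_0$ is supported in $|\xi|\le2$, and the $p_j$ with $j\ge1$ are dilates of one function, supported in $2^{j-1}\le|\xi|\le2^{j+1}$. Let $h$ be smooth on $\mathbb R^2\setminus0$, homogeneous of degree $0$, supported in $\Theta_0$, and equal to $1$ outside $V$. Define
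$$|u|_s=\sum_{j\ge1}2^{sj}\|(hp_j)(D)u\|_{L^1(Y)},\qquad\|u\|=\|u\|_{H^{-\sigma}}+|u|_s .$$
Let $\mathcal B=\mathcal B_\ell$ be the space of distributions supported in $M$ with $\|u\|<\infty$. We also use
$$|u|_w=\sup_{\|\phi\|_{C^r}\le1}|\langle u,\phi\rangle|,\qquad\mathcal E(u)=|u|_s+\|u\|_{H^{-\sigma-1/4}} .$$

The following properties are elementary.

* **(B1)** Closed balls of $\mathcal B$ are compact in $H^{-r}$, by Rellich's theorem and Fatou's lemma. Hence $\mathcal B$ is complete and its unit ball is compact for $|\cdot|_w$.
* **(B2)** $\mathcal B$ contains $\mathcal D=C_c^\infty(\operatorname{int}M)$. If $u\in\mathcal B$ is supported in $\operatorname{int}M$, its mollifications converge to $u$ in $\mathcal B$, by dominated convergence.
* **(B3)** For $\ell<k$, the inclusion and the derivatives $\partial_\theta,\partial_x$ are bounded from $\mathcal B_\ell$ to $\mathcal B_{\ell+1}$, by Bernstein's inequality.
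* **(B4)** We have $|Pu|_w\le C|u|_w$. Separating high and low frequencies gives $\|u\|_{H^{-\sigma-1/4}}\le\delta\|u\|_{H^{-\sigma}}+C_\delta|u|_w$ for every $\delta>0$.

Our main estimate is the following.

**Theorem 2.** *There is $\gamma<1$ such that, for all $G\in\mathcal U$, $u\in\mathcal B$, $\psi\in C^r$ and $n\ge1$,*
$$\|P(\psi u)\|\le C\|\psi\|_{C^r}\|u\|,\tag{4}$$
$$\|P^nu\|\le C\gamma^n\|u\|+C_n|u|_w.\tag{5}$$

## 3. Two analytic lemmas

### The fold

**Lemma 3.** *There is $R>0$ with the following property. Suppose $g:\mathbb R\to\mathbb R$ differs from some map $x\mapsto c-x^2$ by a sufficiently $C^r$-small function. If $v\in H^{-\sigma}(\mathbb R)$ is supported in $I$, then $\|g_*v\|_{H^{-\sigma}}\le C\|v\|_{H^{-\sigma}}$ and*
$$\|1_{\{|\eta|>R\}}(D)\,g_*v\|_{H^{-\sigma}}\le(1+\varepsilon)^2\sqrt2\,4^\ell\,\|v\|_{H^{-\sigma}} .$$

*Proof.* Write
$$[f]^2=\int|\eta||\hat f|^2\,d\eta=\frac1{2\pi}\iint\frac{|f(x)-f(y)|^2}{|x-y|^2}\,dx\,dy .$$
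Dirichlet's principle says that $[f]^2\le\int_{\mathbb H}|\nabla W|^2$ for every $H^1$ extension $W$ of $f$ to the upper half-plane $\mathbb H$. The Poisson extension has Dirichlet integral exactly $[f]^2$.

Let $\phi\in C_c^\infty(\mathbb R)$, and let $\Phi$ be its Poisson extension to both half-planes. For real $b$, the map $z\mapsto b-z^2$ sends $\mathbb H$ conformally onto a slit plane. Taking $W(z)=\Phi(b-z^2)$ gives
$$[\phi(b-x^2)]^2\le\int_{\mathbb C}|\nabla\Phi|^2=2[\phi]^2 .$$

Let $x_0$ be the critical point of $g$ and let $b=g(x_0)$. Then $g=b-y^2$, where $y(x)=\operatorname{sgn}(x-x_0)\sqrt{b-g(x)}$. Since $g''$ is uniformly close to $-2$, the derivative $y'=|g'|/(2\sqrt{b-g})$ is uniformly close to $1$. A change of variables in the double integral therefore gives
$$[\phi\circ g]\le(1+\varepsilon)\sqrt2\,[\phi].\tag{6}$$
By Hölder's inequality and the embedding $H^{1/3}(\mathbb R)\subset L^6$,
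$$\|\phi\circ g\|_{L^2}^2\le C\int_0^\infty|\phi(b-t)|^2t^{-1/2}\,dt\le C\|\phi\|^2_{H^{1/3}}.\tag{7}$$
The double integral also shows that, for $\zeta\in C^1$,
$$[\zeta f]\le\|\zeta\|_\infty[f]+C\|\zeta\|_{C^1}\|f\|_{L^2}.\tag{8}$$

Put $f=\chi\cdot(\phi\circ g)$. Then
$$f^{(\ell)}=\chi\,(g')^\ell\,\phi^{(\ell)}\circ g+\sum_{j<\ell}\zeta_j\,\phi^{(j)}\circ g,$$
where all coefficients are bounded in $C^1$ and $|\chi\,(g')^\ell|\le4^\ell$. Also $\|f\|_{H^\sigma}\le[f^{(\ell)}]+C\|f\|_{H^\ell}$. So (6)–(8) give
$$\|\chi\cdot(\phi\circ g)\|_{H^\sigma}\le(1+\varepsilon)\sqrt2\,4^\ell\|\phi\|_{H^\sigma}+C\|\phi\|_{H^{\sigma-1/6}} .$$
This extends to all $\phi\in H^\sigma$. If $\hat\phi$ is supported in $|\eta|\ge R$, the last term is at most $CR^{-1/6}\|\phi\|_{H^\sigma}$. Take $R$ large and use $\langle g_*v,\phi\rangle=\langle v,\chi\cdot(\phi\circ g)\rangle$. ∎

### Frequencies that do not come from $V$

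The next lemma allows critical points.

**Lemma 4.** *Let $\Psi:Y\to Y$ be $C^r$, let $\psi\in C^r$ be supported in $M'$, and let $q$ be smooth and homogeneous of degree $0$ on $\mathbb R^2\setminus0$. Suppose that $c,L>0$ and that*
$$\operatorname{dist}(D\Psi(z)^T\xi,V)\ge c|\xi|,\qquad|D\Psi(z)^T\xi|\ge L|\xi|$$
*for $z\in\operatorname{supp}\psi$ and $\xi\in\operatorname{supp}q$. Then, for $u\in\mathcal B$,*
$$\sum_{j\ge1}2^{sj}\|(qp_j)(D)\Psi_*(\psi u)\|_{L^1}\le C_qL^{-s}\|\psi\|_\infty|u|_s+C\|\psi\|_{C^r}\|u\|_{H^{-\sigma-1/4}} .$$
*Here $C_q$ depends only on $q$ and $s$. The constant $C$ may also depend on $c$, $L$ and a $C^r$ bound for $\Psi$ on $M'$.*

*Proof.* Put $t=\sigma+1/4$, so that $s+t<r-1$. Fix $j\ge1$ and let $\mathcal T_jf=(qp_j)(D)\Psi_*(\psi f)$. Push-forward does not increase total variation, and the kernels of the operators $(qp_j)(D)$ are bounded in $L^1$. Hence
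$$\|\mathcal T_j\|_{L^1\to L^1}\le C_q\|\psi\|_\infty.\tag{9}$$

Call $j'\ge1$ *high* if $2^{j'}\ge L2^{j-4}$. Put $v_{j'}=(1-h)p_{j'}$ for high $j'$, and $v_{j'}=p_{j'}$ for all other $j'\ge0$. Then
$$u=\sum_{j'\text{ high}}(hp_{j'})(D)u+\sum_{j'\ge0}v_{j'}(D)u\qquad\text{in }H^{-t}.$$
By (9) and a geometric sum over $j$, the first series contributes at most $C_qL^{-s}\|\psi\|_\infty|u|_s$.

For the second series, note that $\|\chi\,v_{j'}(-D)\phi\|_{H^t}\le C2^{tj'}\|\phi\|_\infty$. This follows from Leibniz's rule for integer orders, and then by interpolation. Since $u=\chi u$, duality gives
$$\|v_{j'}(D)u\|_{L^1}\le C2^{tj'}\|u\|_{H^{-t}}.\tag{10}$$
Choose symbols $\tilde v_{j'}$ equal to $1$ on $\operatorname{supp}v_{j'}$ and supported in $|\zeta|\le2^{j'+2}$, with $|\partial^\beta\tilde v_{j'}|\le C_\beta2^{-j'|\beta|}$. For high $j'$, take them supported in a sufficiently thin conic neighbourhood of $V$. We claim that
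$$\|\mathcal T_j\tilde v_{j'}(D)\|_{L^1\to L^1}\le C\|\psi\|_{C^r}2^{-(r-1)J},\qquad J=\max(j,j').\tag{11}$$
Since $\sum_{j,j'}2^{sj+tj'-(r-1)J}<\infty$, the lemma follows from (10) and (11).

For the finitely many pairs with $j'=0$ and $L2^{j-4}\le1$, (11) follows from (9). For every other pair we have
$$|\zeta-D\Psi(w)^T\xi|\ge c'(|\xi|+|\zeta|)\tag{12}$$
whenever $w\in\operatorname{supp}\psi$, $\xi\in\operatorname{supp}qp_j$ and $\zeta\in\operatorname{supp}\tilde v_{j'}$. For high $j'$ this follows from the cone hypothesis. Otherwise it follows from $|\zeta|\le L|\xi|/2$.

By a partition of unity we may assume that $\operatorname{supp}\psi$ has width less than $1$ in $\theta$, and lift it and $\Psi$ to $\mathbb R^2$. The kernel of $\mathcal T_j\tilde v_{j'}(D)$ is then the periodization in $y$ and $z$ of
$$K(y,z)=(2\pi)^{-4}\iiint e^{i\xi\cdot(y-\Psi(w))+i\zeta\cdot(w-z)}(qp_j)(\xi)\,\tilde v_{j'}(\zeta)\,\psi(w)\,dw\,d\xi\,d\zeta .$$
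Integrate by parts $r-1$ times in $w$, using (12). The resulting amplitude $Q$ satisfies
$$|\partial_\xi^\beta\partial_\zeta^{\beta'}Q|\le C_{\beta,\beta'}\|\psi\|_{C^r}2^{-(r-1)J-j|\beta|-j'|\beta'|}.$$
Now integrate by parts in $\xi$ and $\zeta$. With $b_j(y)=4^j(1+2^j|y|)^{-3}$ we obtain
$$|K(y,z)|\le C\|\psi\|_{C^r}2^{-(r-1)J}\int_{\operatorname{supp}\psi}b_j(y-\Psi(w))\,b_{j'}(w-z)\,dw .$$
All the $b_j$ have the same finite integral. Integrating over $y\in\mathbb R^2$ and summing over the translates $z+(n,0)$, $n\in\mathbb Z$, proves (11). ∎

**Corollary 5.** *Let $K\subset M'$ be compact, $\Theta$ a closed cone, and $B$ a bounded set of frequencies. Suppose the $C^r$ map $\Psi_0$ satisfies $D\Psi_0(z)^T\xi\notin V$ for all $z\in K$ and $\xi\in\Theta\setminus0$. Then, for all $\Psi$ that are $C^r$-close to $\Psi_0$ and all $\psi\in C^r$ supported in $K$,*
$$\|1_{\Theta\cup B}(D)\Psi_*(\psi u)\|_{L^2}\le C\|\psi\|_{C^r}\mathcal E(u).$$

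*Proof.* By compactness, Lemma 4 applies with some $q$ equal to $1$ on $\Theta$. If $\hat f$ is supported in $|\xi|\le2^{j+1}$, then $\|f\|_{L^2}\le C2^j\|f\|_{L^1}$. Since $s\ge1$, this handles the dyadic pieces with $j\ge1$. On bounded sets, the Fourier transform of $\Psi_*(\psi u)$ is bounded by $C\|\psi\|_{C^r}\|u\|_{H^{-r}}$. ∎

## 4. Proof of Theorem 2

Replacing $\psi$ by $\chi\psi$, we may assume that $\psi$ is supported in $M'$. Lemma 4 and (3) give
$$|P^n(\psi u)|_s\le C3^{-n}\|\psi\|_\infty|u|_s+C_n\|\psi\|_{C^r}\|u\|_{H^{-\sigma-1/4}},\tag{13}$$
with $C$ independent of $n$. We next prove
$$\|P(\psi u)\|_{H^{-\sigma}}\le\gamma_0\|\psi u\|_{H^{-\sigma}}+C\|\psi\|_{C^r}\mathcal E(u).\tag{14}$$
For this we normalize $\|\psi\|_{C^r}=1$.

Factor $G=E\circ S\circ T$, where
$$T(\theta,x)=(\theta+e_1(\theta,x)/d,\,x),\qquad S(\theta,x)=(\theta,g_\theta(x)),\qquad E(\theta,x)=(d\theta,x).$$
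Here $T$ is a diffeomorphism $C^r$-close to the identity, and $g_\theta(x)$ is the second coordinate of $G\circ T^{-1}(\theta,x)$. Each $g_\theta$ satisfies the hypothesis of Lemma 3. Put
$$\mathcal N(f)^2=\int(1+\xi_2^2)^{-\sigma}|\hat f|^2=\int_{\mathbb T}\|f(\theta,\cdot)\|_{H^{-\sigma}(\mathbb R)}^2\,d\theta,$$
and $\mathcal N_R(f)=\mathcal N(1_{\{|\xi_2|>R\}}(D)f)$. Note that $\|f\|_{H^{-\sigma}}\le\mathcal N(f)\le\|f\|_{L^2}$.

**Step 1: the map $T$.** If $\mathcal U$ is small, the chain rule gives $\|\phi\circ T\|_{H^t}\le(1+\varepsilon)\|\phi\|_{H^t}$ for $t=0$ and $t=r$. By interpolation and duality, $T_*$ has norm at most $1+\varepsilon$ on $H^{-\sigma}$.

On $\{|\xi_1|\le2\kappa|\xi_2|\}$ we have $1+\varepsilon^2\xi_1^2+\xi_2^2\le(1+4\varepsilon^2\kappa^2)(1+\xi_2^2)$. On $\{|\xi_1|\ge2\kappa|\xi_2|\}$, Corollary 5 applies with $\Psi_0=\mathrm{id}$. Therefore
$$\mathcal N(T_*(\psi u))\le(1+\varepsilon)(1+4\varepsilon^2\kappa^2)^{\sigma/2}\|\psi u\|_{H^{-\sigma}}+C\mathcal E(u).\tag{15}$$

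**Step 2: the map $S$.** The distribution $T_*(\psi u)$ is supported in $M$, and by (15) it lies in $L^2(\mathbb T;H^{-\sigma}(\mathbb R))$. Put $w=S_*T_*(\psi u)$. Applying Lemma 3 in each fibre gives
$$\mathcal N_R(w)\le(1+\varepsilon)^2\sqrt2\,4^\ell\,\mathcal N(T_*(\psi u)).\tag{16}$$

**Step 3: the map $E$ and transversality.** Fix $\delta>0$ with $2\pi\delta<(4-\lambda)/(d-4)$. Take finitely many smooth real functions $\rho_b$ on $\mathbb T$ with $\sum_b\rho_b^2=1$, each supported within distance $\delta$ of a point $\theta_b$. Write
$$\rho_b(d\theta)=\sum_{j=0}^{d-1}\rho_{bj}(\theta),$$
where $\rho_{bj}$ is supported within $\delta/d$ of $\theta_{bj}=(\theta_b+j)/d$. Then $\sum_{b,j}\rho_{bj}^2=1$. Set
$$f_{bj}=E_*(\rho_{bj}w)=G_*\big((\rho_{bj}\circ T)\,\psi u\big).$$
We have $\rho_bE_*w=\sum_jf_{bj}$. Since $E$ is injective on $\operatorname{supp}\rho_{bj}\times\mathbb R$ and has Jacobian $d$,
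$$\sum_{b,j}\mathcal N_R(f_{bj})^2=\frac1d\sum_{b,j}\mathcal N_R(\rho_{bj}w)^2=\frac1d\,\mathcal N_R(w)^2.\tag{17}$$

Consider the open cones
$$\Gamma_{bj}=\Big\{\xi:\ \xi_2\ne0,\ \Big|\frac{d\,\xi_1}{A\,\xi_2}+\cos2\pi\theta_{bj}\Big|<\frac4{d-4}\Big\}.$$
For $\mathcal U$ small, $(\rho_{bj}\circ T)\psi$ is supported in $K_{bj}=M'\cap\{|\theta-\theta_{bj}|\le\delta\}$. Suppose that $(\theta,x)\in K_{bj}$, $\xi\ne0$ and $DF(\theta,x)^T\xi\in V$. By (2), $\xi_2\neq0$ and
$$\Big|\frac{d\,\xi_1}{A\,\xi_2}+\cos2\pi\theta\Big|\le\frac{\lambda\kappa}A=\frac\lambda{d-4}.$$
By the choice of $\delta$, this implies $\xi\in\Gamma_{bj}$. So Corollary 5 applies to the complement of $\Gamma_{bj}$ and gives
$$\|f_{bj}-1_{\Gamma_{bj}}(D)f_{bj}\|_{L^2}\le C\mathcal E(u).$$

For fixed $b$, Lemma 1 shows that each $\xi$ lies in at most $m$ of the cones $\Gamma_{bj}$. The Cauchy–Schwarz inequality at each frequency gives
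$$\mathcal N_R\Big(\sum_j1_{\Gamma_{bj}}(D)f_{bj}\Big)^2\le m\sum_j\mathcal N_R(f_{bj})^2 .$$
Since $\mathcal N_R(E_*w)^2=\sum_b\mathcal N_R(\rho_bE_*w)^2$, we conclude from (17) that
$$\mathcal N_R(P(\psi u))\le\sqrt{m/d}\ \mathcal N_R(w)+C\mathcal E(u).\tag{18}$$

**Step 4: conclusion.** The strip $\{|\xi_2|\le R\}$ lies in the union of $\Theta_0$ and a bounded set. By Corollary 5, it contributes at most $C\mathcal E(u)$ to $\|P(\psi u)\|_{H^{-\sigma}}$. Together with (15), (16) and (18), this proves (14). Inequalities (13) and (14) give (4).

Fix $\gamma$ with $\max(\gamma_0,1/2)<\gamma<1$. Put $x_n=\|P^nu\|_{H^{-\sigma}}$ and $y_n=|P^nu|_s$. By (13), (14) and (B4),
$$y_n\le C3^{-n}\|u\|+C_n|u|_w,\qquad x_{n+1}\le\gamma x_n+Cy_n+C_n|u|_w ,$$
with $C$ independent of $n$. Iterating the second inequality proves (5). ∎

## 5. Proofs of Theorem A and Corollary B

Fix $G\in\mathcal U$. The arguments of this section apply to each space $\mathcal B=\mathcal B_\ell$.

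### The peripheral spectrum

Hennion's theorem [H] states that a bounded operator satisfying (5), on a Banach space whose unit ball is relatively compact for $|\cdot|_w$, has essential spectral radius at most $\gamma$. So the spectral projection $\Pi$ of $P$ for $\{|z|\ge1\}$ has finite rank.

By (B2), $\Pi\mathcal B\subset P\mathcal B\subset\overline{\mathcal D}$. Since $\Pi\mathcal B$ is finite-dimensional, it equals $\Pi\mathcal D$. For $u\in\mathcal D$ the measures $P^nu$ have bounded total variation, so $|P^n\Pi u|_w$ is bounded. Thus $P$ is power bounded on $\Pi\mathcal B$, and
$$P^n=\sum_{\omega\in\Omega}\omega^n\Pi_\omega+O(\tau_0^n)\tag{19}$$
in operator norm. Here $\tau_0<1$, $\Omega$ is a finite subset of the unit circle, and
$$\Pi_\omega=\lim_{n\to\infty}\frac1n\sum_{j<n}\omega^{-j}P^j .$$
For other $\omega$ on the unit circle this limit is $0$.

The eigenspace $\mathcal V_\omega=\Pi_\omega\mathcal B=\Pi_\omega\mathcal D$ therefore consists of measures. For $0\le u\in\mathcal D$ we have $|\Pi_\omega u|\le\Pi_1u$. The space $\mathcal V_1$ is nonzero and is spanned by invariant probability measures.

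We shall use the following fact.

> $(*)$ If $\mu\in\mathcal V_1$ is a positive measure, $f\in L^\infty(\mu)$, $|\omega|=1$ and $f\circ G=\bar\omega f$, then $f\mu\in\mathcal V_\omega$.

Indeed, $G_*(f\mu)=\omega f\mu$. Take smooth $\psi_n\to f$ in $L^1(\mu)$. By (4), $P(\psi_n\mu)\in\mathcal B$. The measure $\bar\omega\,\Pi_\omega P(\psi_n\mu)\in\mathcal V_\omega$ differs from $f\mu$ by at most $\|\psi_n-f\|_{L^1(\mu)}$ in total variation. Since $\mathcal V_\omega$ is finite-dimensional, $(*)$ follows.

Apply $(*)$ to indicators of invariant sets. A positive $\mu\in\mathcal V_1$ has at most $\dim\mathcal V_1$ disjoint invariant sets of positive measure, and its ergodic components lie in $\mathcal V_1$. Hence $\mathcal V_1$ has a basis $\mu_1,\dots,\mu_N$ of ergodic probability measures.

### Basins

Take smooth real functions $\psi_1,\dots,\psi_N$ with $\int\psi_b\,d\mu_b=0$, and let $0\le u\in\mathcal D$. Put
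$$Z_n=\prod_{b=1}^N\Big(\frac1n\sum_{j=1}^n\psi_b\circ G^j\Big)^2 .$$
We claim that $\int Z_nu\,d\mathrm{Leb}=O(1/n)$.

Expand the product. Terms with a repeated time contribute $O(1/n)$. Let $Q_bv=P(\psi_bv)$, which is a bounded operator by (4). Each ordering of the $2N$ distinct times contributes
$$n^{-2N}\sum_{\substack{n_1,\dots,n_{2N}\ge0\\ n_1+\dots+n_{2N}\le n-2N}}\big\langle Q_{b_{2N}}P^{n_{2N}}\cdots Q_{b_1}P^{n_1}Pu,\ 1\big\rangle,$$
where every index $b$ occurs among $b_1,\dots,b_{2N}$.

Write $P^j=\Pi_1+R_j$. By (19), the partial sums of the $R_j$ are bounded. A term containing a factor $R_{n_i}$ thus contributes $O(1/n)$, as one sees by summing over $n_i$ first. The ergodic theorem gives $\Pi_1Q_{b'}\mu_b=(\int\psi_{b'}\,d\mu_b)\,\mu_b$, so the term containing only factors $\Pi_1$ vanishes. This proves the claim.

It follows that $Z_{n^2}\to0$ almost everywhere in $M$. Since the $\psi_b$ are bounded, also $Z_n\to0$ almost everywhere. Apply this to $\psi_b=\phi_b-\int\phi_b\,d\mu_b$, with each $\phi_b$ ranging over a countable uniformly dense set of smooth functions.

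For almost every point, every limit $\nu$ of its empirical measures then satisfies
$$\prod_b\Big(\int\phi_b\,d\nu-\int\phi_b\,d\mu_b\Big)=0$$
for all such choices. Hence $\nu\in\{\mu_1,\dots,\mu_N\}$. The set of limits of the empirical measures is connected, so it is a single point.

Thus the basins $B_b$ of the $\mu_b$ cover almost all of $M$. For $u\in\mathcal D$ we get $\Pi_1u=\sum_b(\int_{B_b}u)\,\mu_b$. Since $\Pi_1\mathcal D=\mathcal V_1$, every $B_b$ has positive measure. This proves part 1 of Theorem A.

### Mixing

Let $\mu=\mu_b$. The eigenvalues of $f\mapsto f\circ G$ on $L^2(\mu)$ form a group, and the eigenfunctions have constant modulus. By $(*)$ this group is finite, so it consists of the $p$-th roots of unity for some $p$. If $\mu$ is mixing, then $p=1$.

Consequently $\mu$ has $p$ ergodic components $\nu$ under $G^p$, cyclically permuted by $G$. Their densities with respect to $\mu$ are linear combinations of eigenfunctions. So $\nu\in\mathcal B$, by $(*)$.

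Conversely, suppose that $G_*(f\mu)=\omega f\mu$ with $0\ne f\in L^\infty(\mu)$ and $|\omega|=1$. Then $\int(\bar f\circ G)f\,d\mu=\omega\|f\|_2^2$. Equality in the Cauchy–Schwarz inequality gives $f\circ G=\bar\omega f$, so $\omega^p=1$.

For $\psi\in C^r$ we have $|\Pi_\omega P(\psi\nu)|\le p\|\psi\|_\infty\,\mu$. Hence $\Pi_\omega P(\psi\nu)=0$ unless $\omega^p=1$. By (4) and (19), $P^{pn}(\psi\nu)$ converges exponentially fast in $\mathcal B$. By ergodicity its limit is $(\int\psi\,d\nu)\,\nu$. Therefore
$$|\operatorname{Cor}^\nu_{pn}(\phi,\psi)|\le C\tau_0^n\|\phi\|_{C^r}\|\psi\|_{C^r}.$$
For $C^\beta$ observables, mollification at scale $\delta$ gives the bound $C(\delta^\beta+\tau_0^n\delta^{-2r})\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}$. Taking $\delta=\tau_0^{n/(2r+\beta)}$ completes the proof of Theorem A. ∎

### Proof of Corollary B

Only the large deviation bound remains. Suppose $N=1$ and $\mu=\mu_1$ is mixing. The inequality $|\Pi_\omega u|\le\Pi_1u$ and the argument above show that $\Omega=\{1\}$. Hence
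$$P^nu=\langle u,1\rangle\,\mu+O(\tau_0^n\|u\|).\tag{20}$$

By uniform approximation we may assume that $\phi$ is smooth with $\int\phi\,d\mu=0$. By (4), the operators $L_tu=P(e^{t\phi}u)$ depend analytically on $t$. Their simple leading eigenvalue is $1+t\int\phi\,d\mu+O(t^2)=1+O(t^2)$. For small real $t$ it follows that
$$\int\exp\Big(t\sum_{j<n}\phi\circ G^j\Big)d\mu=\langle L_t^n\mu,1\rangle\le Ce^{Ct^2n}.$$
Markov's inequality, with small $t$ of both signs, gives the result. ∎

## 6. Proof of Theorem C

We follow the idea of [GL] of using a scale of spaces. Write $P_t=(G_t)_*$, and let $t$ range over a compact interval. By Section 5, the fixed space of $P_t$ in each $\mathcal B_\ell$ is $\mathbb C\mu_t$.

We first show that
$$\|u\|_{\mathcal B_\ell}\le C\|(1-P_t)u\|_{\mathcal B_\ell}\qquad\text{if }u\in\mathcal B_\ell\text{ and }\langle u,1\rangle=0.\tag{21}$$
If not, there are $t_n\to t$ and unit vectors $u_n$ of mass zero with $(1-P_{t_n})u_n\to0$. Applying (5) with a fixed large iterate gives $\liminf|u_n|_w>0$. By (B1), a subsequence converges in $H^{-r}$ to a nonzero $u\in\mathcal B_\ell$. This $u$ has mass zero and satisfies $P_tu=u$, which is a contradiction.

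For smooth $\phi$, the curve $t\mapsto\chi\cdot(\phi\circ G_t)$ is $C^k$ in $H^r$. For $j\le k$ define
$$\langle P_t^{(j)}u,\phi\rangle=\langle u,\partial_t^j(\phi\circ G_t)\rangle .$$
By the chain rule, $P_t^{(j)}u$ is a finite sum of terms $\partial^\beta P_t(c_tu)$ with $|\beta|\le j$ and $c_t$ bounded in $C^r$. By (4) and (B3), the operators $P_t^{(j)}:\mathcal B_\ell\to\mathcal B_{\ell+j}$ are uniformly bounded when $\ell+j\le k$.

We prove by induction on $\ell\le k$ that $t\mapsto\mu_t\in H^{-r}$ is $C^\ell$, and that its $j$-th derivative $\mu_t^{(j)}$ is bounded in $\mathcal B_j$ for each $j\le\ell$.

For $\ell=0$, boundedness follows from (5) and $|\mu_t|_w\le1$. Continuity follows from (B1) and the uniqueness of the fixed vector of mass one.

Assume the statement for some $\ell<k$. Differentiating $\mu_t=P_t\mu_t$ gives
$$(1-P_t)\mu_t^{(\ell)}=f_t:=\sum_{j=1}^\ell\binom\ell jP_t^{(j)}\mu_t^{(\ell-j)} .$$
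The curve $f_t$ is $C^1$ as a distribution, and $f_t'$ is bounded in $\mathcal B_{\ell+1}$. The difference quotient $w_\delta=(\mu_{t+\delta}^{(\ell)}-\mu_t^{(\ell)})/\delta$ has mass zero and satisfies
$$(1-P_{t+\delta})w_\delta=\frac1\delta\int_t^{t+\delta}\big(f'_v+P_v^{(1)}\mu_t^{(\ell)}\big)\,dv .$$
The integral is taken in the sense of distributions. By (B1) and convexity, the right side is bounded in $\mathcal B_{\ell+1}$. By (21), so is $w_\delta$.

As $\delta\to0$, every limit point $w$ of $w_\delta$ in $H^{-r}$ lies in $\mathcal B_{\ell+1}$, has mass zero, and solves
$$(1-P_t)w=f_t'+P_t^{(1)}\mu_t^{(\ell)} .$$
By (21) such a solution is unique. So $\mu_t^{(\ell+1)}$ exists and is bounded in $\mathcal B_{\ell+1}$. The right side of the last equation is continuous in $t$ as a distribution. The same compactness and uniqueness argument therefore shows that $\mu_t^{(\ell+1)}$ is continuous in $H^{-r}$. This completes the induction.

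Finally, $(1-P_t)\mu_t'=P_t^{(1)}\mu_t$. If $\mu_t$ is mixing, then (20) in $\mathcal B_1$ gives $\mu_t'=\sum_{n\ge0}P_t^nP_t^{(1)}\mu_t$, with exponential convergence. Pairing with $\phi$ gives the stated formula. ∎

## 7. Proof of Theorem D

We use two known facts.

* The parameter $a$ is a limit of parameters $c$ for which $0$ is periodic under $c-x^2$. For such $c$, the basin of this superattracting cycle is dense in the interval of points with bounded orbit (see [MS]).
* The density of the SRB measure of a Viana map is bounded below by a positive constant on some open ball $U$. Indeed, [ALP] constructs the measure from a full-branch expanding induced map on a ball, with bounded distortion and integrable return time.

Take such a $c$ close to $a$, and let $p$ be the period of $0$. Put $\alpha=|c-a|/\sin(2\pi/(d-1))$. For one of the two fixed points $\theta_0=\pm1/(d-1)$ of the base map, $F$ acts on the fibre over $\theta_0$ as $c-x^2$.

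The preimages of $\theta_0$ are dense in $\mathbb T$. So some vertical segment in $U$ is eventually mapped onto a nondegenerate segment of that fibre, which meets the basin of the cycle. Hence there are $z_1\in U$ and $n_0$ with
$$F^{n_0+jp}(z_1)=(\theta_0,x_j),\qquad|x_j|\le e^{-j}\quad\text{for all }j\ge0 .$$

Let $L\ge4d$ be a Lipschitz constant for $F$ on $M$. For large $n$ put
$$K=\big\lceil2\sqrt{n\log L}\,\big\rceil,\qquad\delta=L^{-n_0-pK}e^{-K}.$$
Let $B$ be the closed ball of radius $\delta$ about $z_1$. Then $B\subset U$ and $n_0+pK<n$.

For $z\in B$ and $1\le j\le K$, the second coordinate of $F^{n_0+jp}(z)$ has modulus at most $2e^{-j}$. Since $|\det DF|=2d|x|$, the Jacobian is at most $Le^{-j}$ at these points, and at most $L$ everywhere on $M$. Thus
$$|\det DF^n|\le L^ne^{-K^2/2}\le L^{-n}\quad\text{on }B .$$
So $\mathrm{Leb}(F^nB)\to0$. By absolute continuity, $\mu(F^nB)\le1/2$ for large $n$.

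Let $\phi$ be the indicator of $F^nB$. Choose $\psi\ge0$ supported in $B$, with $\|\psi\|_{C^1}\le1$ and $\psi\ge c_1\delta$ on the concentric ball of radius $\delta/2$. Since $\phi\circ F^n=1$ on $B$,
$$\operatorname{Cor}_n^\mu(\phi,\psi)=\big(1-\mu(F^nB)\big)\int\psi\,d\mu\ \ge\ c_2\delta^3\ \ge\ e^{-C\sqrt n}.\qquad∎$$
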